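\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\FM}{\operatorname{FM}}

\title{Heights of Fourier--Mukai partners and a finiteness theorem for Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Faltings height of a variety with trivial canonical bundle is a derived invariant, up to a constant depending only on the dimension. We also bound the diameter of the Ricci-flat metric in terms of this height and a scale invariant measure $\theta$ of local positivity, which may be computed on any blow-up. It follows that the Fourier--Mukai partners with $\theta$ bounded below form finitely many deformation classes, up to conjugation. Those with $b_2=1$ are finite in number, and in dimension three the simply connected ones form finitely many birational classes. No bound on the degree or on the topological type of a partner is assumed.
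\end{abstract}

\section{Introduction}

Two smooth projective varieties over $\C$ are \emph{Fourier--Mukai partners} if their bounded derived categories of coherent sheaves are equivalent. We write $\FM(X)$ for the set of partners of $X$ up to isomorphism.

Kawamata conjectured that $\FM(X)$ is finite \cite{Ka02}. This is true for surfaces and abelian varieties (\cite{BM01}, \cite{Ka02}, \cite{Or02}), and $\FM(X)$ is always countable \cite{AT09}. Lesieutre found a counterexample among rational threefolds \cite{Le15}. The conjecture is open for Calabi--Yau manifolds of dimension at least three, even if partners are counted up to birational equivalence.

The question is tied to the birational Torelli problem. Uehara constructed arbitrarily large sets of mutually non-birational minimal threefolds of Kodaira dimension one which are derived equivalent and have Hodge isometric third cohomology \cite{Ue09}. Non-birational Calabi--Yau partners appear in \cite{BC09}, \cite{OR18} and \cite{BCP20}. One would like to know that this ambiguity is finite. Inside a bounded family it is, by Hodge theory (Lemma \ref{lem:bounded}). The difficulty is that partners can have different degrees and topological types, as in \cite{BC09}. For a K3 surface the degree is controlled by the discriminant of the Euler form, but for a Calabi--Yau threefold that form is unimodular.

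We attack this difficulty with heights. For a smooth projective $n$-fold $X$ with trivial canonical bundle, put
\[
\theta(X)=\sup\frac{\varepsilon(A)}{(H^n)^{1/n}}\in(0,1].
\]
The supremum runs over ample $\Q$-divisors $H$ on $X$, birational morphisms $\pi\colon X'\to X$ with $X'$ smooth projective, and ample $\Q$-divisors $A$ on $X'$ such that $\pi^*H-A$ is effective. Here $\varepsilon(A)$ is the infimum of the Seshadri constants of $A$ at the points of $X'$. A lower bound for $\theta$ does not by itself bound the degree: for K3 surfaces of Picard number one, $\theta$ tends to $1$ as the degree grows \cite{Kn08}.

\paragraph{Heights and Ricci-flat metrics.}
If $X$ is defined over a number field $F$, it has a Faltings height $h(X)$, whose definition (\S\ref{sub:height}) uses no polarization.

\begin{thm}\label{thm:height}
Let $X$ be a smooth projective $n$-fold with trivial canonical bundle over a number field $F$.
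\begin{enumerate}
\item There is an integer $e_n$, depending only on $n$, such that
$|h(X)-h(Y)|\le\log e_n$ for every Fourier--Mukai partner $Y$ of $X$ over $\overline\Q$.
\item Suppose that $\theta(X)>\epsilon>0$. After a finite extension of $F$ there is an ample line bundle $L$ on $X$ such that
\[
\frac1{[F:\Q]}\sum_{\sigma\colon F\to\C}\operatorname{diam}(X_\sigma,\omega_\sigma)^2\le C\,(h(X)+C).
\]
Here $\omega_\sigma$ is the Ricci-flat K\"ahler form with $\int\omega_\sigma^n=1$ whose class is proportional to $c_1(L_\sigma)$, and $C$ depends only on $n$ and $\epsilon$.
\end{enumerate}
\end{thm}

Part (ii) is modelled on the period theorem for abelian varieties (\cite{MW93}, \cite{GR14}). The group law is replaced by Wronskians, which send sections of powers of $L$ to sections of powers of $L$ because the canonical bundle is trivial.

\paragraph{Finiteness of Fourier--Mukai partners.}
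Our main result is the following. A \emph{conjugate} of a complex variety is its base change by an automorphism of $\C$.

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective $n$-fold with trivial canonical bundle. For $\epsilon>0$ put
$\FM_\epsilon(X)=\{Y\in\FM(X)\mid\theta(Y)>\epsilon\}$.
\begin{enumerate}
\item There are finitely many deformation classes such that every member of $\FM_\epsilon(X)$ has a conjugate in one of them.
\item Only finitely many members of $\FM_\epsilon(X)$ have $b_2=1$.
\item If $n=3$, the simply connected members of $\FM_\epsilon(X)$ form finitely many birational classes.
\end{enumerate}
\end{thm}

The passage from bounded diameter to deformation classes uses the recent finiteness theorem for noncollapsed K\"ahler manifolds \cite{NC26}. Part (iii) also uses the work of Wilson and M.-L.~Li on Calabi--Yau structures on a fixed manifold (\cite{Wi21}, \cite{Li1}, \cite{Li2}).

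Theorem \ref{thm:main} falls short of Kawamata's conjecture, because we do not prove that $\theta$ is bounded below on $\FM(X)$. In the cases (ii) and (iii) it shows that this is the only missing point: along any infinite sequence of mutually non-birational partners, $\theta$ must tend to zero.

\paragraph{Plan of the paper.}
In \S\ref{sec:height} we define the height, compare the heights of partners, and estimate Wronskians on a Ricci-flat manifold. This gives Theorem \ref{thm:height}. In \S\ref{sec:finite} we specialize from $\C$ to $\overline\Q$ and deduce Theorem \ref{thm:main}.

\paragraph{Notation and conventions.}
Varieties are geometrically connected. The absolute value at a place $v$ of $F$ extends the usual one on $\Q$, and $n_v=[F_v:\Q_v]/[F:\Q]$. On a K\"ahler manifold we put $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$. A partner of $X$ has the same dimension as $X$, and its canonical bundle is trivial if that of $X$ is \cite[Proposition 4.1]{Hu06}.

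\section{Heights of varieties with trivial canonical bundle}\label{sec:height}

\subsection{The height}\label{sub:height}

Let $X$ be as in Theorem \ref{thm:height}, let $\Omega$ generate $H^0(X,K_X)$, and let $v$ be a finite place. A \emph{chart} at $v$ consists of a finite extension $K/F_v$, a smooth connected affine $\mc O_K$-scheme $\mc U$ with nonempty irreducible special fiber, and an \'etale $K$-morphism $g\colon\mc U_K\to X_K$. Let $\xi$ be the generic point of the special fiber. The discrete valuation ring $\mc O_{\mc U,\xi}$ defines an absolute value $|\cdot|_\xi$ on $K(\mc U)$ extending $|\cdot|_v$. Write $g^*\Omega=f\eta$, where $\eta$ generates $\Omega^n_{\mc U/\mc O_K}$ at $\xi$, and put
\[
|\Omega|_{\mc U}=|f|_\xi,\qquad \|\Omega\|_v=\sup_{\mc U}|\Omega|_{\mc U}.
\]
We may always shrink $\mc U$ around $\xi$ and enlarge $K$. In particular a generically \'etale rational map $g$ suffices to define a chart. The norm $\|\Omega\|_v$ is a version of those of Kontsevich--Soibelman and Temkin (\cite{KS06}, \cite{Te16}).

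\begin{ex}\label{ex:chart}
Suppose that near some point $X$ is isomorphic to a neighbourhood of the origin in a hypersurface $f(z_0,\dots,z_n)=0$, where $f=z_0+(\text{terms of degree}\ge2)$. Suppose that $\Omega=(p/q)\,dz_1\wedge\dots\wedge dz_n$ for polynomials with $p(0)=q(0)=1$. Any $X$ has such a presentation after extending $F$ and scaling $\Omega$. Let $c$ be a positive integer which clears the denominators of all coefficients of $f,p,q$. Then $f(cz)/c$, $p(cz)$ and $q(cz)$ have integral coefficients, and $f(cz)/c=0$ is smooth along the zero section. This gives, at every finite place, a chart with $|\Omega|_{\mc U}=|c|_v^n$.
\end{ex}

Let $\mc X$ be a projective model of $X$ over $\mc O_F$. Some multiple $a\Omega$ extends to a section of $\Omega^n_{\mc X/\mc O_F}$. The map $g$ of a chart extends to $\Spec\mc O_{\mc U,\xi}$ by properness, so $\|\Omega\|_v\le|a|_v^{-1}$. Hence $0<\|\Omega\|_v<\infty$. Moreover $\|\Omega\|_v=1$ whenever $\mc X$ is smooth at $v$ and $\Omega$ generates its relative canonical sheaf there.

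For an infinite place put $\|\Omega\|_v^2=|\int_{X_v}\Omega\wedge\overline\Omega|$. We define
\[
h(X)=-\sum_v n_v\log\|\Omega\|_v .
\]
This does not depend on $\Omega$, by the product formula, and it is unchanged by extensions of $F$.

\subsection{Proof of Theorem \ref{thm:height}(i)}

Let $Y$ be another such $n$-fold over $F$. An $n$-cycle $\Gamma$ on $Y\times X$ gives a map $\Gamma_*\colon H^0(K_Y)\to H^0(K_X)$. If $\Gamma$ is a subvariety which dominates $X$, this map is pull-back to $\Gamma$ followed by the trace. Other subvarieties act by zero. Over $\C$ it agrees with the action of $\Gamma$ on cohomology.

\begin{lem}\label{lem:trace}
If $\Gamma$ has integer coefficients, then $\|\Gamma_*\Omega_Y\|_v\le\|\Omega_Y\|_v$ at every finite place.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is a subvariety dominating both factors. Let $\mc U$ be a chart of $X$. The pull-back of $\Gamma\to X$ is a finite \'etale algebra over $K(\mc U)$. Let $\mc V\to\mc U$ be the normalization in this algebra. By the reduced fiber theorem (\cite{Ep73}, \cite{BLR95}), after enlarging $K$ and normalizing again, $\mc V$ is smooth over $\mc O_K$ at all the points $\xi_i$ above $\xi$. Each $\xi_i$ then defines a chart $\mc V_i$ of $Y$.

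Choose $a\in K$ with $|a|_v=\max_i|\Omega_Y|_{\mc V_i}$. The pull-back of $\Omega_Y/a$ is regular at every $\xi_i$. For a finite morphism between smooth $\mc O_K$-schemes of the same dimension, the duality trace takes regular top forms to regular top forms, and it is the usual trace on the \'etale locus. Therefore $|\Gamma_*\Omega_Y|_{\mc U}\le|a|_v\le\|\Omega_Y\|_v$.
\end{proof}

Now let $\mc P$ be the kernel of an equivalence $D^b(Y)\to D^b(X)$. We may assume that it is defined over $F$. The codimension $n$ component of $\operatorname{ch}(\mc P)\sqrt{\operatorname{td}(Y\times X)}$ is a universal rational polynomial in the rank of $\mc P$ and in Chern classes. So it has the form $\Gamma/e_n$, with $\Gamma$ integral and $e_n$ depending only on $n$. Put $\Omega_X=\Gamma_*\Omega_Y/e_n$.

At each infinite place the cohomological transform is defined over $\Q$, and it preserves the grading by $p-q$ and the Mukai pairing \cite[Propositions 5.39 and 5.44]{Hu06}. Hence it sends $\Omega_Y$ to $\Omega_X$, and $\|\Omega_X\|_v=\|\Omega_Y\|_v$. At a finite place Lemma \ref{lem:trace} gives $\|\Omega_X\|_v\le|e_n|_v^{-1}\|\Omega_Y\|_v$. Summing over all places, we get $h(Y)\le h(X)+\log e_n$. The other inequality follows by symmetry. \qed

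\subsection{Wronskians}

Put
\[
r_j=\binom{j+n-1}{n-1},\qquad N_j=\binom{j+n}{n},\qquad M_j=\frac1n\sum_{|a|\le j}|a|=\binom{j+n}{n+1},
\]
where $a$ runs over multi-indices in $n$ variables. For a line bundle $\mc L$ on a smooth $n$-fold, the bundle of $j$-jets of $\mc L$ has rank $N_j$ and determinant $\mc L^{N_j}\otimes K^{M_j}$. So $N_j$ sections $s_i$ of $\mc L$ determine a section of this determinant. In \'etale coordinates and a local frame it is
\[
W_j(s_1,\dots,s_{N_j})=\det\bigl(\partial^as_i/a!\bigr)_{|a|\le j,\ i}\,(dz_1\wedge\dots\wedge dz_n)^{M_j}.
\]
The formula makes sense on a smooth scheme over any base, since the operators $\partial^a/a!$ do.

For $m\ge1$ we shall use the product $W=W_0W_1\cdots W_m$, each factor having its own arguments. It is multilinear in $N$ sections and takes values in $\mc L^N\otimes K^M$, where
\begin{equation}\label{eq:NM}
N=\sum_{j\le m}N_j=\binom{m+n+1}{n+1},\qquad M=\sum_{j\le m}M_j=\frac{mN}{n+2}.
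\end{equation}
It commutes with pull-back by generically \'etale maps. It satisfies $W(fs_1,\dots,fs_N)=f^NW(s_1,\dots,s_N)$ for a section $f$ of any line bundle. If a space of sections generates the $m$-jets at every point, its Wronskians $W$ have no common zero.

\subsection{Wronskians on a Ricci-flat manifold}

In this subsection $X$ is a complex projective $n$-fold with trivial canonical bundle, $L$ is ample, and $\omega$ is the Ricci-flat form with $\int\omega^n=1$ and class proportional to $c_1(L)$. Let $D$ be the diameter and let $\mu=\omega^n$. Give $K_X$ the flat metric induced by $\omega$. Give $L^k$ a metric whose local weights $\varphi$ satisfy $i\partial\bar\partial\varphi=\kappa\omega$, where $\kappa=2\pi k(L^n)^{1/n}$.

\begin{prop}\label{prop:wronskian}
For $0<\tau<1$ there are constants $c,C>0$, depending only on $n$ and $\tau$, with the following property. If $k$ is sufficiently large in terms of $X$, $L$ and $\tau$, and if $\tau\kappa\le m\le\kappa$, then
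\[
\sup_X|W(s_1,\dots,s_N)|\le e^{M(C-cD^2)}\prod_i\sup_X|s_i|
\]
for all $s_i\in V:=H^0(X,L^k)$.
\end{prop}

The first two steps of the proof adapt the classical Pl\"ucker formulas for associated curves, and the Ahlfors--Schwarz argument, to higher dimension.

\begin{proof}
We may assume that $V$ generates the $m$-jets on a nonempty open set, since otherwise $W=0$. Let $X^\circ$ be the largest such set. Given a Hermitian inner product on $V$, let $u_j$ be the logarithm of the squared norm of $W_j$, viewed as a section of $\bigwedge^{N_j}V^*\otimes L^{kN_j}\otimes K_X^{M_j}$. The function $U=\sum_{j\le m}u_j$ is upper semicontinuous, smooth on $X^\circ$, and equal to $-\infty$ elsewhere.

\emph{Step 1.} We first prove a differential inequality for the $u_j$. At a point of $X^\circ$ choose coordinates and a frame of $L^k$ which are unitary at that point. The functionals $\partial^a$ with $|a|\le j$ span a holomorphic subbundle $\mc D_j$ of the trivial bundle with fiber $V^*$. The quotient $S_j=\mc D_j/\mc D_{j-1}$ inherits a metric and has the basis $E_a=\partial^a/\sqrt{a!}$, $|a|=j$. Let $r_jg_j$ be the logarithm of the Gram determinant of this basis at the point. Then
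\begin{equation}\label{eq:ug}
u_j=\sum_{i\le j}r_ig_i-\sum_{|a|\le j}\log a!.
\end{equation}
For $j<m$ the second fundamental form of $\mc D_j$ in the direction $\partial_p$ is the map $\partial_p\colon S_j\to S_{j+1}$. As $K_X$ is flat, the curvature formula for a subbundle gives
\[
\Delta u_j=\sum_p\|\partial_p\|^2-nN_j\kappa\quad(j<m),\qquad \Delta u_m\ge-nN_m\kappa,
\]
with Hilbert--Schmidt norms.

Consider the auxiliary metrics for which the $E_a$ are orthonormal. For them $\sum_p\partial_p^*\partial_p=j+n$ on $S_j$, and $\sum_p\partial_p\partial_p^*=j+1$ on $S_{j+1}$. Choose bases of $S_j$ and $S_{j+1}$ which are orthonormal for the auxiliary metrics and orthogonal for the inherited ones, with squared lengths $\lambda_\alpha$ and $\lambda'_\beta$. Then
\[
\sum_p\|\partial_p\|^2=\sum_{\alpha,\beta}c_{\alpha\beta}\,\lambda'_\beta/\lambda_\alpha ,
\]
where $c_{\alpha\beta}\ge0$ has row sums $j+n$ and column sums $j+1$. The sum of all entries is $(j+n)r_j=nN_j$. Put $\delta_j=g_{j+1}-g_j$. The inequality of arithmetic and geometric means yields
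\begin{equation}\label{eq:toda}
\Delta u_j\ge nN_j\,(e^{\delta_j}-\kappa)\qquad(j<m).
\end{equation}

\emph{Step 2.} Let $\chi$ be a smooth function with $\Delta\chi\le C_0$, where $C_0$ depends only on $n$ and will be fixed in Step 3. Equip $V$ with the form $\int|s|^2e^{-\kappa\chi}d\mu$. We claim that for large $k$, uniformly in $\chi$,
\begin{equation}\label{eq:step2}
e^{u_0-\kappa\chi}\le C_1\kappa^n,\qquad U\le N\kappa\chi+C_2M,
\end{equation}
where $C_1$ depends only on $n$, and $C_2$ only on $n$ and $\tau$.

The function $f=|s|^2e^{-\kappa\chi}$ satisfies $\Delta f\ge-(n+C_0)\kappa f$. By the mean value inequality for nonnegative Ricci curvature \cite{LT91}, $f(y)$ is at most a dimensional constant times the average of $f$ on $B(y,\kappa^{-1/2})$. For large $k$ these balls have almost Euclidean volume. This proves the first inequality.

For the second, work at a point where $U-N\kappa\chi$ is maximal. There \eqref{eq:toda} gives
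\begin{equation}\label{eq:max}
\sum_{j<m}nN_je^{\delta_j}\le(n+C_0)N\kappa .
\end{equation}
By \eqref{eq:ug} we can write
\[
U=Nu_0+\sum_{j<m}b_j\delta_j-\sum_{j\le m}\sum_{|a|\le j}\log a!,\qquad b_j=\sum_{i=j+1}^m(m-i+1)r_i .
\]
Here $0<b_j\le N$ and $\sum b_j=nM$. Apply the inequality $\delta\le\log q+e^\delta/q$ to $\delta_j$ and
\[
q_j=\frac{b_j\kappa}{m\,nN_j}\le C\kappa\Bigl(\frac m{j+1}\Bigr)^n .
\]
Using \eqref{eq:max}, \eqref{eq:NM} and $\sum_{j<m}\log(m/(j+1))\le m$, we obtain
\[
\sum_{j<m}b_j\delta_j\le nM\log\kappa+CM .
\]
On the other hand $a!\ge(|a|/ne)^{|a|}$, and $t\log t\ge t\log m-m$ for $t\ge0$. Hence
\[
\sum_{j\le m}\sum_{|a|\le j}\log a!\ge nM\log m-CM .
\]
The maximum of $U-N\kappa\chi$ is therefore at most
$N\log(C_1\kappa^n)+nM\log(1/\tau)+CM$. The first term is $o(M)$ as $k\to\infty$. This proves \eqref{eq:step2}.

\emph{Step 3.} We now bring in the diameter. Fix $x\in X$ and put $\ell=\eta D$, with $0<\eta<1/4$ to be chosen. There is a point $x'$ at distance $R\ge D/2$ from $x$. The ball $B(x,2\ell)$ lies in the annulus about $x'$ with radii $R\pm2\ell$. The Bishop--Gromov inequality gives
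\[
\mu(B(x,2\ell))\le1-\Bigl(\frac{R-2\ell}{R+2\ell}\Bigr)^{2n}\le16n\eta .
\]
By \cite[Theorem 6.33]{CC96} there is a smooth function $0\le\psi\le1$, supported in $B(x,2\ell)$, with $\psi(x)=1$ and $|\Delta\psi|\le C_0\ell^{-2}$. Put $\chi=-\ell^2\psi$.

For $0\le t\le1$ let $G(t)$ be the determinant of the form $\int|s|^2e^{-t\kappa\chi}d\mu$ relative to the form with $t=0$. Write $u_j^t$ and $U^t$ for the associated functions. The first inequality of \eqref{eq:step2}, applied to $t\chi$, gives
\[
\frac d{dt}\log G(t)=-\kappa\int\chi\,e^{u^t_0-t\kappa\chi}\,d\mu\le16n\eta\,C_1\kappa^{n+1}\ell^2 .
\]
All eigenvalues of the form with $t=1$ relative to the form with $t=0$ are at least $1$. Hence $u_j^0\le u_j^1+\log G(1)$ for every $j$. By \eqref{eq:step2},
\[
U^0(x)\le C_2M-N\kappa\ell^2+16n\eta\,C_1(m+1)\kappa^{n+1}\ell^2 .
\]
We have $N\ge(m+1)\tau^n\kappa^n/(n+1)!$. So we can choose $\eta$, depending only on $n$ and $\tau$, such that the last term is at most $N\kappa\ell^2/2$. Since $N\kappa\ge M$, we get
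\[
U^0(x)\le M\,(C_2-\eta^2D^2/2).
\]
This holds at every $x$. The $L^2(\mu)$-norm of a section is at most its supremum, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:height}(ii)}

After clearing denominators and extending $F$, we have an ample line bundle $L$ on $X$, a birational morphism $\pi\colon X'\to X$ and an effective divisor $Z$ on $X'$ such that $A=\pi^*L(-Z)$ is ample and $\varepsilon(A)>\epsilon(L^n)^{1/n}$. Seshadri constants measure the asymptotic generation of jets \cite[Theorem 6.4]{De92}. Generation of jets is an open condition and is preserved by taking multiples. So there are $k_0,m_0$ such that
\begin{equation}\label{eq:jets}
A^{k_0}\text{ generates the $m_0$-jets at every point of $X'$},\qquad m_0/k_0>\epsilon(L^n)^{1/n}.
\end{equation}
The same holds for $(k,m)=(qk_0,qm_0)$ with any $q\ge1$. We also have $m/k\le(A^n)^{1/n}\le(L^n)^{1/n}$. Thus Proposition \ref{prop:wronskian} applies with $\tau=\epsilon/2\pi$ when $q$ is large.

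\emph{Step 1.} We define a height on sections. Choose a finite set $\Sigma$ of finite places outside which $(X,L)$ has a smooth projective model and $\Omega$ generates its canonical sheaf. For a finite place $v\notin\Sigma$, let $\|s\|_v$ be the norm on $H^0(X,L^k)$ given by this model.

For $v\in\Sigma$ choose a chart $\mc U_v$ and a generator $e_v$ of $g^*L$ on its generic fiber. We choose the charts so that
\[
\sum_{v\in\Sigma}n_v\log\bigl(\|\Omega\|_v/|\Omega|_{\mc U_v}\bigr)\le1 .
\]
After extending $F$, we may assume that each $\mc U_v$ is defined over $\mc O_{F_v}$ and has an $\mc O_{F_v}$-point. Put $\|s\|_v=|g^*s/e_v^k|_\xi$.

At an infinite place let $\|s\|_v$ be the supremum norm for the $k$-th power of a fixed metric on $L$ with Ricci-flat curvature form, and let $D_v$ be the diameter of the normalized metric. For $s\ne0$ put
\[
\hgt(s)=\sum_vn_v\log\|s\|_v .
\]
Then $\hgt(ss')\le\hgt(s)+\hgt(s')$.

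For $s_1,\dots,s_N\in H^0(X,L^k)$ put $\widetilde W(s_1,\dots,s_N)=W(s_1,\dots,s_N)/\Omega^M$. This is a section of $L^{kN}$. In \'etale coordinates on a chart, the operators $\partial^a/a!$ preserve $\mc O_{\mc U,\xi}$. Hence $\|\widetilde W\|_v\le|\Omega|_{\mc U_v}^{-M}\prod\|s_i\|_v$ for $v\in\Sigma$, and $\|\widetilde W\|_v\le\prod\|s_i\|_v$ at the other finite places. At an infinite place the pointwise norm of $\Omega$ is a dimensional constant times $\|\Omega\|_v$. So for large $q$ Proposition \ref{prop:wronskian} gives, whenever $\widetilde W\neq0$,
\begin{equation}\label{eq:gain}
\hgt(\widetilde W(s_1,\dots,s_N))\le\sum_i\hgt(s_i)-M\gamma,\qquad
\gamma=c\sum_{v\mid\infty}n_vD_v^2-h(X)-C .
\end{equation}
Here $c$ and $C$ depend only on $n$ and $\epsilon$. It remains to show that $\gamma\le0$.

\emph{Step 2.} Let $R_l(t)\subset H^0(X,L^l)$ be the span of the sections of height at most $tl$. Regard $V_l=H^0(X',A^l)$ as a subspace of $H^0(X,L^l)$, and put
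\[
t_0=\inf\{t\mid V_l\subset R_l(t)\text{ for all large }l\}.
\]
The ring $\bigoplus V_l$ is finitely generated, so $t_0<\infty$.

We check that $t_0>-\infty$. For $v\in\Sigma$ the image of $\mc U_v(\mc O_{F_v})$ in $X(F_v)$ is open and nonempty. By \cite[Th\'eor\`eme 1.3]{MB89} there is a point $x$ of $X$, over a finite extension in which $\Sigma$ splits completely, all of whose localizations above $\Sigma$ lie in these open sets. We may take $x$ in the open set over which $\pi$ is an isomorphism and $Z$ is empty.

At every place, the value at $x$ of a section $s$ of $L^l$ is bounded by $C_v^l\|s\|_v$, where $C_v=1$ for almost all $v$. By the product formula, $\hgt(s)\ge-C_xl$ whenever $s(x)\ne0$, with $C_x$ independent of $s$ and $l$. For large $l$ the space $V_l$ contains a section which does not vanish at $x$. Hence $t_0\ge-C_x$.

\emph{Step 3.} Let $t>t_0$. Take $q$ so large that $V_k\subset R_k(t)$ and \eqref{eq:gain} holds. Let $B\subset H^0(X,L^{kN})$ be the span of the sections $\widetilde W(s_1,\dots,s_N)$ with all $s_i\in V_k$. By multilinearity, \eqref{eq:gain} and \eqref{eq:NM},
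\[
B\subset R_{kN}(t'),\qquad t'=t-\frac{m_0}{(n+2)k_0}\,\gamma .
\]

Let $E\ge0$ be the divisor of the form $\pi^*\Omega$. By \eqref{eq:jets}, the Wronskians of sections of $A^k$ have no common zero on $X'$. Therefore the pull-back of $B$ generates the line bundle
\[
\mc B=\pi^*L^{kN}(-kNZ+ME).
\]
Write $l=pkN+r$ with $0\le r<kN$. Since $Z$ and $E$ are effective,
\[
V_l\subset H^0(X',\pi^*L^r\otimes\mc B^p)\subset H^0(X,L^l).
\]
As $B$ generates $\mc B$, the module $\bigoplus_{p\ge0}H^0(X',\pi^*L^r\otimes\mc B^p)$ is finitely generated over $\operatorname{Sym}B$ for each $r$. So every element of $V_l$ is a linear combination of products, each consisting of one of finitely many fixed sections and $p-O(1)$ elements of $B$. It follows that $V_l\subset R_l(t'+O(1/l))$, and hence $t_0\le t'$. Letting $t$ decrease to $t_0$, we obtain $\gamma\le0$. \qed

\section{Finiteness of Fourier--Mukai partners}\label{sec:finite}

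In this section $X$ is a smooth complex projective $n$-fold with trivial canonical bundle.

\subsection{Specialization to number fields}

\begin{lem}\label{lem:special}
There is a number $h_0$, depending only on $X$, with the following property. For each $Y\in\FM_\epsilon(X)$ there is a smooth projective variety $Y_0$ with trivial canonical bundle over a number field $F$ such that $h(Y_0)\le h_0$ and $\theta(Y_0)>\epsilon$. Moreover, for every $\sigma\colon F\to\C$, the variety $Y_{0,\sigma}$ is deformation equivalent to a conjugate of $Y$.
\end{lem}

\begin{proof}
Choose a local presentation $f,p,q$ of $(X,\Omega)$ as in Example \ref{ex:chart}. Spread $X$, $\Omega$ and the presentation out over a finitely generated ring $\Lambda\subset\C$, so that the family is smooth and $\Omega$ generates its relative canonical sheaf. By Noether normalization, after inverting an integer $b$ we may assume that $\Lambda$ is finite over a polynomial ring $\Z[1/b][t_1,\dots,t_d]$. Let $\mc S$ be the set of homomorphisms $s\colon\Lambda\to\overline\Q$ which send all $t_j$ to roots of unity. It is Zariski dense in $\Spec\Lambda_\Q$.

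We claim that $h(X_s)$ is bounded above for $s\in\mc S$. A fixed power $c$ of $b$ clears the denominators of the coefficients of $f,p,q$ at every $s\in\mc S$. By Example \ref{ex:chart}, the finite places contribute at most $n\log c$ to $h(X_s)$. The complex points $\sigma\circ s$ all lie in the preimage of the unit torus in $(\Spec\Lambda)(\C)$. This preimage is compact, so $|\int\Omega\wedge\overline\Omega|$ has a positive lower bound on it. The claim follows.

Now let $Y\in\FM_\epsilon(X)$. Over a finitely generated ring $\Lambda'$ with $\Lambda\subset\Lambda'\subset\C$, spread out $Y$, its volume form, a pair of mutually inverse kernels, and data satisfying \eqref{eq:jets} for $Y$. The image of $\Spec\Lambda'_\Q$ contains a dense open subset of $\Spec\Lambda_\Q$. So some $s\in\mc S$ extends to $s'\colon\Lambda'\to\overline\Q$. Put $Y_0=Y_{s'}$. Then $\theta(Y_0)>\epsilon$, and $h(Y_0)\le h(X_s)+\log e_n$ by Theorem \ref{thm:height}(i).

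Finally, $\sigma\circ s'$ lies on an irreducible component of $\Spec\Lambda'_\C$. Every such component contains a point given by an injective homomorphism $\Lambda'\to\C$, and the fiber over that point is a conjugate of $Y$.
\end{proof}

\subsection{Bounded families}

The next two lemmas use standard arguments.

\begin{lem}\label{lem:bounded}
A smooth projective family over a base of finite type contains only finitely many Fourier--Mukai partners of $X$, up to isomorphism.
\end{lem}

\begin{proof}
We may assume that the base $S$ is smooth and that all fibers have trivial canonical bundle. Let $T_X\subset H^n(X,\Q)$ be the smallest rational Hodge substructure containing $H^{n,0}(X)$. It is also the smallest rational subspace of $H^*(X,\Q)$ which contains $H^{n,0}(X)$ and is graded by $p-q$. Hence an equivalence $D^b(X)\to D^b(Y)$ induces a Hodge isometry $T_X\to T_Y$. The space $T_Y$ is primitive for any polarization, and $e_n$ times the isometry is integral.

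Thus a partner $Y_s$ carries an integral Hodge class $\iota\in\operatorname{Hom}(T_X,H^n_{\rm prim}(Y_s))$ which is injective and has a fixed norm. By \cite[Theorem 1.1]{CDK95}, the pairs $(s,\iota)$ of this kind form an algebraic variety finite over $S$. Along each smooth connected stratum of this variety, $\iota(\Omega_X)$ is a flat generator of $H^{n,0}(Y_s)$. Contraction with a volume form is injective on $H^1(Y_s,T_{Y_s})$, so the Kodaira--Spencer map vanishes along the stratum. The fibers over each of the finitely many strata are therefore isomorphic.
\end{proof}

\begin{lem}\label{lem:flops}
Let $\mc M$ be a closed oriented simply connected $6$-manifold. There is a number $v$ with the following property. Every Calabi--Yau threefold with underlying manifold $\mc M$ is birational to a smooth Calabi--Yau threefold carrying a nef and big line bundle of volume at most $v$.
\end{lem}

\begin{proof}
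The Calabi--Yau structures on $\mc M$ form finitely many classes under deformation through Calabi--Yau threefolds. For $b_2=1$ this holds because the degree is fixed. For $b_2=2$ it is due to Wilson \cite{Wi21}, and for $b_2\ge3$ to Li (\cite[Theorem 1.2]{Li1}, \cite[Corollary 1.2]{Li2}). Fix one class, and an ample line bundle of degree $d$ on one of its members.

Let $Y$ be any member. Its Kuranishi space is smooth, and line bundles extend uniquely over it, since $H^1(\mc O_Y)=H^2(\mc O_Y)=0$. In particular the Kuranishi family is projective, and the locus where a given line bundle is ample is empty or dense. Consider the condition that $Y$ has a line bundle of cube $d$ which is ample on a general small deformation. By openness of versality this condition is locally constant in families. Hence it holds throughout the class.

Using the Hilbert scheme of $Y$, we get a smooth projective family $\mc Y$ over an algebraic curve with central fiber $Y$, and a line bundle on $\mc Y$ which is ample of degree $d$ on the general fiber. Its relative ample model exists by \cite{BCHM}. The map to this model is crepant for the plt pair $(\mc Y,Y)$, and it does not contract the full fiber $Y$. So the new central fiber $Y'$ is birational to $Y$, has canonical singularities and trivial canonical class, and carries an ample integral Weil divisor of volume $d$.

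By \cite[Corollary 1.6]{Bi23}, klt Calabi--Yau varieties of fixed dimension with a nef and big integral divisor of bounded volume form a bounded family. Thus $Y'$ has a very ample divisor of bounded degree. Pull it back to a $\Q$-factorial terminalization of $Y'$. The latter is connected to $Y$ by flops, so it is smooth \cite{Ko89}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use the following case of the deformation finiteness theorem of \cite{NC26}.

\begin{thm}[\cite{NC26}]\label{thm:noncollapsed}
Given $n$ and $v_0,D_0>0$, the compact Ricci-flat K\"ahler $n$-folds with volume at least $v_0$ and diameter at most $D_0$ form finitely many deformation classes.
\end{thm}

Let $Y\in\FM_\epsilon(X)$ and take $Y_0$ as in Lemma \ref{lem:special}. By Theorem \ref{thm:height}(ii), some $Y_{0,\sigma}$ has a Ricci-flat K\"ahler form with $\int\omega^n=1$ and squared diameter at most $C(h_0+C)$. This bound does not depend on $Y$. Theorem \ref{thm:noncollapsed} and the last assertion of Lemma \ref{lem:special} now give (i). In particular each $Y$ has a conjugate $Y^c$ whose underlying oriented manifold belongs to a fixed finite list. This is all that we use below.

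Suppose that $b_2(Y)=1$. Then $b_2(Y^c)=1$, and the cup product determines the degree of the ample generator of $Y^c$. Degrees are invariant under conjugation, so $Y$ has a polarization of bounded degree. These partners therefore form a bounded family (for instance by \cite[Corollary 1.6]{Bi23}). Lemma \ref{lem:bounded} gives (ii).

Suppose that $n=3$ and $Y$ is simply connected. The group $\pi_1(Y^c)$ has trivial profinite completion. It is finitely generated and virtually abelian by the Beauville--Bogomolov decomposition, so it is trivial. Thus Lemma \ref{lem:flops} applies to $Y^c$, with a number $v$ independent of $Y$. Its conclusion is invariant under conjugation. Hence $Y$ is birational to a smooth Calabi--Yau threefold $Y''$ with a nef and big line bundle of volume at most $v$.

The threefolds $Y''$ form a bounded family by \cite[Corollary 1.6]{Bi23}. They are partners of $X$, because birational Calabi--Yau threefolds are derived equivalent \cite{Br02}. Lemma \ref{lem:bounded} gives (iii). \qed

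\begin{remark}
The hypothesis on $\theta$ enters only through \eqref{eq:jets}. Every variety satisfies \eqref{eq:jets} for some $\epsilon>0$, but the constants in Proposition \ref{prop:wronskian} degenerate as $\epsilon\to0$. Generation of jets at a general point would not be enough for our argument. Step 3 of the proof of Theorem \ref{thm:height}(ii) needs the base ideal of the Wronskians to be no more singular than that of their arguments at every point.
\end{remark}

\end{document}
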